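# Liftings of Nichols algebras are cocycle deformations: beyond diagonal type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Angiono and García Iglesias proved that every finite-dimensional pointed Hopf algebra with abelian group of group-likes is a cocycle deformation of its associated graded Hopf algebra. We prove this, together with generation in degree one, for all solvable groups. The result holds for arbitrary realizations of the corresponding braidings over semisimple Hopf algebras. The main step is a classification-free theorem: Hopf cocycles on a bosonized Nichols algebra with finite braid group images are unobstructed.

## 1. Introduction

The field $k$ is algebraically closed of characteristic zero, $H$ is a semisimple Hopf algebra, and $V\in{}^H_H\mathcal{YD}$ is finite-dimensional. Write $B=\mathfrak B(V)=T(V)/J$ for the Nichols algebra, $A=B\#H$ for its bosonization, and
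$$M=M(V)=J/(VJ+JV)\cong \operatorname{Tor}_2^B(k,k)$$
for the graded Yetter–Drinfeld module of minimal relations. A *lifting* is a Hopf algebra $L$ whose coradical is the Hopf subalgebra $H$, with $\operatorname{gr}L\cong A$.

### Known results

After [AS, Mas], Angiono and García Iglesias [AG] proved that all liftings are cocycle deformations of $A$ if $V$ is of diagonal type, the realization is principal, and $\dim B<\infty$. Generation in degree one for diagonal type is due to Angiono [An]. The core of [AG] is a computer-assisted, case-by-case proof that every admissible deformation parameter comes from a cocycle.

Hopf algebras that are pointed and of odd dimension have diagonal braidings, and are treated in [AHV]. Outside diagonal type, the results I know concern particular families:

- the groups $\mathbb S_3$ and $\mathbb S_4$ [GM], and some affine racks [GV];
- the families $\alpha_r,\gamma_r,\delta_r,\varepsilon_r,\phi_4$ of Heckenberger and Vendramin [ALS];
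- some of their exceptional examples of rank two [AnS, AGu].

### New results

Suppose that the braided vector space $V$ can be realized over a finite group. It is then a Yetter–Drinfeld module over the group $G_V\subset GL(V)$ generated by the operators of its support. Two objects *centralize* each other if $c^2=\mathrm{id}$ on their tensor product. The *twist* $\theta$ acts on the component of degree $g$ by $g$. It is a scalar on each simple object.

A simple summand of $V$ over $G_V$ is *isolated* if it centralizes all the other summands. Call $V$ **tame** if $\dim\mathfrak B(V)<\infty$ and, for each isolated summand $W$ whose support generates a non-abelian group, both $W$ and $W^*$ satisfy
$$M(W)_n\ne0\ \Longrightarrow\ \theta_W^{\,n}\notin\{\theta_W,-1\}.\tag{$*$}$$

**Theorem 1.** *Let $L$ be a finite-dimensional Hopf algebra whose coradical is a Hopf subalgebra $H$, with infinitesimal braiding $V$. If the braided vector space $V$ is tame, then $\operatorname{gr}L\cong\mathfrak B(V)\#H$, and $L$ is a cocycle deformation of $\mathfrak B(V)\#H$. The hypothesis holds whenever the braided vector space $V$ can be realized over a finite solvable group.*

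No condition is imposed on the realization over $H$.

**Corollary.** *A finite-dimensional pointed Hopf algebra with solvable group of group-likes is generated by group-like and skew-primitive elements, and is a cocycle deformation of its associated graded Hopf algebra.*

Theorem 1 rests on two results that use no classification and allow $\dim B=\infty$. Say that $V$ has *finite monodromy* if each braid group acts on $V^{\otimes n}$ through a finite group. This holds over any finite group $G$, since a braid acts on each $V_{g_1}\otimes\dots\otimes V_{g_n}$ by an element of $G^n\rtimes\mathbb S_n$.

Our cocycle convention is that $A^\sigma$ has product $\sigma^{-1}(a_{(1)},b_{(1)})\,a_{(2)}b_{(2)}\,\sigma(a_{(3)},b_{(3)})$.

**Theorem 2.** *If $V$ has finite monodromy, there are Hopf cocycles $\sigma_\lambda$ on $A$, indexed by all $\lambda\in\operatorname{Hom}_H(M,k)$, with the following property. If $\lambda$ and $\lambda'$ agree in degrees $<n$, then so do $\sigma_\lambda$ and $\sigma_{\lambda'}$, and the degree $n$ part of $\sigma_{\lambda'}-\sigma_\lambda$ is a Hochschild cocycle representing $\lambda'_n-\lambda_n$.*

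**Theorem 3.** *If $V$ has finite monodromy and $\operatorname{Hom}_{\mathcal{YD}}(M,V)=0$, then every lifting is isomorphic to some $A^{\sigma_\lambda}$.*

**Scope.** To my knowledge, every known finite-dimensional Nichols algebra over a finite group comes from a tame braiding. I do not prove that tameness is automatic, so the general non-solvable case remains open. I also do not treat the infinite-dimensional coradicals allowed in [AG].

**Sources of ideas.** The cyclic structure of §2 is a form of Hopf cyclic homology, due to Connes–Moscovici, with a braided version by Khalkhali–Pourkia. That degeneration implies unobstructedness is the Bogomolov–Tian–Todorov principle; compare [KKP]. The cochains in §4 are Quillen's [Q]. The link with perverse sheaves is due to Kapranov–Schechtman, and weights in that setting are studied by Ma [Ma]. The condition $\operatorname{Hom}_{\mathcal{YD}}(M,V)=0$ comes from [AKM], and the link between rigidity and generation from Meir [Me].

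## 2. The cyclic structure on the bar complex

Let $R$ be a Hopf algebra with invertible antipode in a braided category. Let $\Omega$ act on $R^{\otimes p}$ as the full twist composed with $(S^2)^{\otimes p}$. The identities
$$S^2m=m(S^2\otimes S^2)c^2,\qquad \Delta S^2=c^2(S^2\otimes S^2)\Delta$$
show that $\Omega$ commutes with all morphisms built from the Hopf structure and the braiding.

Give $Y=R^{\otimes p}$ the diagonal left coaction $\delta$. By the antipode axioms,
$$u=(S\otimes\mathrm{id})\delta:Y\to R\otimes Y,\qquad v=c_{Y,R}^{-1}(S^{-1}\otimes\mathrm{id})\delta:Y\to Y\otimes R$$
are both isomorphisms onto the coinvariants $Z_p$ of $R^{\otimes(p+1)}$. Their inverses are $\varepsilon\otimes\mathrm{id}$ and $\mathrm{id}\otimes\varepsilon$. The morphism $t=(S^2\otimes\mathrm{id})c_{Y,R}$ satisfies $tv=u$, so it preserves $Z_p$.

Number the factors from $0$ to $p$. For $i<p$ let $d_i$ multiply factors $i$ and $i+1$, and put $d_p=d_0t$. Let the degeneracies insert units. Then $d_it=td_{i-1}$ for $1\le i\le p$. This follows from naturality of $c$ when $i<p$, and from the formula for $S^2m$ when $i=p$. Thus $Z_\bullet$ is a paracyclic object, with $t^{p+1}=\Omega$.

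Transported along $u$, it is the bar complex $R^{\otimes\bullet}$ with trivial coefficients, and
$$t=(\mathrm{id}^{\otimes p}\otimes\varepsilon)\,u.\tag{2.1}$$
As in any paracyclic object, $\Omega$ is chain homotopic to the identity [GJ].

Now take $R=B$. On $V^{\otimes n}$ the operator $\Omega$ is the full twist, so the full twist acts trivially on $M$. Hence, if $V=\bigoplus V_i$ is a sum of simple modules over a group, with twists $\theta_i$,
$$\theta\text{ acts on the part of }M\text{ of multidegree }(n_i)\text{ by }\prod_i\theta_i^{n_i}.\tag{2.2}$$

## 3. Purity

Consider the linear braided category freely generated by a connected graded bialgebra $(\mathfrak a_i)_{i\ge0}$. This bialgebra automatically has an invertible antipode. For $n\ge1$, let $\mathcal B_n$ be the full subcategory on the objects $\mathfrak a_{n_1}\otimes\dots\otimes\mathfrak a_{n_p}$ with $\sum n_i=n$. A *module* is a linear functor from $\mathcal B_n$ to finite-dimensional vector spaces. The Nichols algebra defines a module $F_B$, with values $B_{n_1}\otimes\dots\otimes B_{n_p}$.

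By §2, $\Omega$ is a natural automorphism of every module $F$, and
$$K_p(F)=\bigoplus_{n_1+\dots+n_p=n,\ n_i\ge0}F(\mathfrak a_{n_1}\otimes\dots\otimes\mathfrak a_{n_p})$$
is a paracyclic vector space. Put
$$\kappa=(-1)^pt,\qquad C(F)=K(F)/(1-\Omega),\qquad C^\kappa(F)=C(F)/(1-\kappa).$$
On modules where $\Omega$ is semisimple, $C$ and $C^\kappa$ are exact and $H_*(C(F))=H_*(K(F))$.

Call $F$ *good* if $H_*(C(F))\to H_*(C^\kappa(F))$ is injective. This property passes to direct sums and direct summands.

**Proposition 3.1.** *If $V$ has finite monodromy, then $F_B$ is semisimple and all its quotients are good.*

We use the following theorem of Kapranov and Schechtman [KS2]. Over $\mathbb C$, the category of modules is equivalent to the category of perverse sheaves on $X=\operatorname{Sym}^n\mathbb C$ that are constructible for the stratification by multiplicities. The sheaf attached to $F$ is an explicit Cousin complex; see [KS1, Theorem 3.3.1 and §4] and [KS3, §3]. It has two properties:

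- On the open stratum its monodromy is $F(\mathfrak a_1^{\otimes n})$, up to the sign character.
- Its stalk at the origin is the normalized complex of $K(F)$. Thus $H^{-p}$ of the stalk is $H_p(K(F))$, naturally in $F$.

*Proof.* The module $F_B$ is determined by the braid representation $V^{\otimes n}$, which is defined over $\overline{\mathbb Q}$. We may therefore take $k=\mathbb C$.

Multiplication $V^{\otimes n}\to B_{n_1}\otimes\dots\otimes B_{n_p}$ is surjective, and comultiplication in the other direction is injective. So $F_B$ has no nonzero submodule or quotient that vanishes on $\mathfrak a_1^{\otimes n}$. It is therefore the intermediate extension of a local system with finite monodromy. In particular it is semisimple, and it is a direct summand of the complexification of a pure polarizable Hodge module [Sa].

We show that every pure polarizable Hodge module $P$, constructible for our stratification, has good complexification. We use induction on the dimension of the support. We may assume that $P$ has weight $w$, and that its strict support is the closure of a stratum $j:U\hookrightarrow X$. A subscript $0$ denotes the stalk at the origin.

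If $U$ is the small diagonal, the stalk lies in degree $-1$, so only $H_1(C(P))$ is nonzero. Since $C_0(P)=0$, Connes' exact sequence shows that $P$ is good.

Otherwise $0\notin U$. The stratum is affine, being a finite quotient of a hyperplane complement. So there is an exact sequence of mixed Hodge modules
$$0\to Q\to j_!j^*P\to P\to0.$$
The middle term has weights $\le w$ and has no quotient supported on the boundary. Hence $Q$ has weights $\le w-1$. Thus $P'=Q/W_{w-2}Q$ is pure with smaller support, and is good by induction.

The operator $\Omega$ is semisimple on the semisimple perverse sheaf underlying $P$. It is therefore semisimple on $j_!j^*P$ and on all its subquotients.

Dilations contract $X$ to $0$ and preserve the strata, so $H^i(P_0)\cong H^i(X,P)$. The left side has weights $\le w+i$ and the right side has weights $\ge w+i$. Since $(j_!j^*P)_0=0$, it follows that
$$H^{i+1}(Q_0)\cong H^i(P_0)$$
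is pure of weight $w+i$. But $H^{i+1}((W_{w-2}Q)_0)$ has weights $\le w+i-1$, so it maps to zero in $H^{i+1}(Q_0)$. Therefore $H^{i+1}(Q_0)\to H^{i+1}(P'_0)$ is injective.

We obtain injections
$$H_p(C(P))\hookrightarrow H_{p-1}(C(Q))\hookrightarrow H_{p-1}(C(P'))\hookrightarrow H_{p-1}(C^\kappa(P')).$$
By naturality of connecting maps, the composite factors through $H_p(C^\kappa(P))$. So $P$ is good. ∎

## 4. Proof of Theorem 2

Apply §2 to the ordinary Hopf algebra $A$, and write $\bar a=S^2(a)$. The faces and the operator (2.1) descend to the quotient
$$k\otimes_HA\otimes_H\dots\otimes_HA\otimes_Hk=(B^{\otimes p})_H.$$
There they agree with the braided operators for $B$. Indeed,
$$S_A(bh)=S_H(h)S_H(b_{(-1)})S_B(b_{(0)}),$$
and the two factors from $H$ disappear in the quotient.

Let $\mathcal C^p=\prod_n\mathcal C^p_n$ be the space of $\Omega$-invariant functionals on this quotient, where $n$ is the total degree. Let $b$ be the Hochschild differential. Then $H^2(\mathcal C_n)=\operatorname{Hom}_H(M_n,k)$. The class of a cocycle $f$ is the restriction to $J_n$ of
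$$x_1\otimes\dots\otimes x_n\mapsto f(x_1\cdots x_{n-1},x_n).\tag{4.1}$$
For $n\geq1$, the complex $\mathcal C_n$ is dual to $C((F_B)_H)$. Proposition 3.1 gives:
$$\text{every cocycle in }\mathcal C_n\text{ is a }\kappa\text{-invariant cocycle plus a coboundary.}\tag{4.2}$$

Let $b'$ be $b$ without its last face, and put $N=\sum_{i=0}^p\kappa^i$ on $\mathcal C^p$. As in any cocyclic module, $b'$ is exact, $(1-\kappa)b=b'(1-\kappa)$, and $Nb'=bN$ [Lo, §2.1].

Let $\sigma\in\mathcal C^2$ have $\sigma_0=\varepsilon\otimes\varepsilon$ and $\sigma_1=0$. Define
$$x*y=x_{(1)}y_{(1)}\sigma(x_{(2)},y_{(2)}),\qquad \Phi(x,y,z)=(x*y)*z-x*(y*z).$$
The product $*$ is left $A$-colinear, $H$-balanced and $H$-bilinear, and it commutes with $S^2$. By colinearity, $\Phi$ is determined by $\varepsilon\Phi$.

**Lemma 4.1.** *If $\Phi$ vanishes in total degrees $<n$, then the degree $n$ part $o$ of $\varepsilon\Phi$ lies in $b\,\mathcal C^2_n$.*

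*Proof.* We view cochains as functionals on $Z_\bullet$.

*Step 1: a trace identity.* We claim that
$$\varepsilon(x*y)=\varepsilon(\bar y*x)\quad\text{on }Z_1\text{, in degrees }<n.\tag{4.3}$$
Let $f(x,y)$ be the difference of the two sides. It vanishes in degrees $0$ and $1$, where $*$ is the original product. On $Z_2$, in degrees $<n$, associativity gives
$$f(x*y,z)-f(x,y*z)+f(\bar z*x,y)=0.$$
So a lowest nonzero component of $f$ of degree $<n$ would be a Hochschild 1-cocycle. Such cocycles vanish in degrees $\ge2$, because $A$ is generated in degrees $\le1$. This proves (4.3).

*Step 2: curvature cochains.* Put $\omega(x,y)=x*y-xy$. This map lowers degree by at least two. Direct expansion gives
$$\omega(xy,z)-\omega(x,yz)=x*\omega(y,z)-\omega(x,y)*z+\Phi(x,y,z).\tag{4.4}$$
From now on all arguments have total degree $n$. Once $\omega$ has been applied, the degree is $<n$, so we may omit brackets and use (4.3).

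For $l\ge1$ put
$$\omega^l(a_1,\dots,a_{2l})=\omega(a_1,a_2)*\dots*\omega(a_{2l-1},a_{2l}),$$
and define
$$\psi_l=\varepsilon\,\omega^l(a_0,\dots,a_{2l-1})\in\mathcal C_n^{2l-1},\qquad \varphi_l=\varepsilon\big(a_0*\omega^l(a_1,\dots,a_{2l})\big)\in\mathcal C_n^{2l}.$$
Terms containing both $\Phi$ and $\omega$ vanish for degree reasons. Hence (4.4) telescopes to
$$(b'\omega^l)(a_0,\dots,a_{2l})=a_0*\omega^l(a_1,\dots,a_{2l})-\omega^l(a_0,\dots,a_{2l-1})*a_{2l}+\delta_{l,1}\Phi.$$
Together with (4.3), this gives
$$b'\psi_l=(1-\kappa)\varphi_l\qquad(l\ge2).\tag{4.5}$$
Apply the same formula to the middle faces of $b\varphi_l$, and use (4.3) again. We get
$$\begin{aligned}b\varphi_l(a_0,\dots,a_{2l+1})={}&\varepsilon\big((a_0a_1-a_0*a_1)*\omega^l(a_2,\dots,a_{2l+1})\big)\\&+\varepsilon\big((\bar a_{2l+1}*a_0-\bar a_{2l+1}a_0)*\omega^l(a_1,\dots,a_{2l})\big)-\delta_{l,1}o.\end{aligned}$$
The first two terms add up to $-(1+\kappa)\psi_{l+1}$. By (4.3), $\psi_{l+1}$ is $\kappa^2$-invariant. Therefore
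$$b\varphi_l=-\tfrac1{l+1}N\psi_{l+1}-\delta_{l,1}o\qquad(l\ge1).\tag{4.6}$$

*Step 3: descent.* We show by descending induction that, for $l\ge2$, $N\psi_l$ is the coboundary of a $\kappa$-invariant cochain. This is clear if $2l>n$, since then $\psi_l=0$.

Suppose that $l\ge2$ and $N\psi_{l+1}=b\chi$, with $\kappa\chi=\chi$. By (4.6), $\varphi_l+\chi/(l+1)$ is a cocycle. By (4.2) it equals $\chi'+b\eta$, with $\kappa\chi'=\chi'$. Then (4.5) gives
$$b'\psi_l=(1-\kappa)b\eta=b'(1-\kappa)\eta.$$
Hence $\psi_l=(1-\kappa)\eta+b'\xi$ for some $\xi$, and $N\psi_l=bN\xi$. This completes the induction.

Finally, $o=-b\varphi_1-\frac12N\psi_2$ is a coboundary. ∎

Adding $\eta\in\mathcal C^2_n$ to $\sigma$ changes $o$ by $-b\eta$. For each $n$, fix a linear right inverse $s_n$ of $b:\mathcal C^2_n\to b\,\mathcal C^2_n$, and a linear choice of cocycles $f_{\lambda_n}$ representing the classes $\lambda_n$. For $n\ge2$ define recursively
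$$(\sigma_\lambda)_n=s_n(o)+f_{\lambda_n},$$
where $o$ is computed from the components of degree $<n$.

The resulting product $*$ is associative. Left and right multiplication by $1$ are idempotent and unitriangular, so $1$ is its unit. Thus $\sigma_\lambda$ is a normalized Hopf cocycle. It is convolution invertible because its degree zero part is $\varepsilon\otimes\varepsilon$. The property in Theorem 2 holds by construction. ∎

## 5. Proof of Theorem 3

Let $L$ be a lifting, put $\mathcal T=T(V)\#H$, and let $\pi:\mathcal T\to A$ be the projection. The space
$$\{x\in\ker\varepsilon_L:\ \Delta x-x\otimes1\in H\otimes L\}$$
is a Yetter–Drinfeld module under the adjoint action and the coaction $x\mapsto\Delta x-x\otimes1$. It is an extension of $V$ by $\ker\varepsilon_H$, and it splits because ${}^H_H\mathcal{YD}$ is semisimple. A splitting gives a filtered Hopf surjection $\pi_L:\mathcal T\to L$ with $\operatorname{gr}\pi_L=\pi$.

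The cocycle $\sigma_\lambda$ does not change multiplication by elements of $H$. So the identity on $H$ and $V$ likewise gives $\pi_\lambda:\mathcal T\to A^{\sigma_\lambda}$. Its kernel $I_\lambda$ satisfies $\operatorname{gr}I_\lambda=J\#H$.

Call $\lambda$ *$n$-close* if
$$\pi_L(I_\lambda\cap\mathcal T_{\le m})\subset L_{m-n}\quad\text{for all }m,$$
where $L_i$ is the coradical filtration, taken to be zero for $i<0$. Every $\lambda$ is 1-close. We show that an $n$-close parameter becomes $(n+1)$-close after a change of $\lambda_n$.

If $\lambda$ is $n$-close, then $\pi_L$ induces a $\mathcal T$-bimodule map $d:J\#H\to A$ of degree $-n$. Since $I_\lambda$ is a coideal, taking leading terms gives
$$\Delta d=(d\otimes\pi+\pi\otimes d)\Delta.$$
Suppose that $d$ vanishes in degrees $<m$. Then $d|_{J_m}$ factors through $M_m$, it is $H$-linear for the adjoint action, and
$$\Delta d(r)=d(r)\otimes1+r_{(-1)}\otimes d(r_{(0)})\qquad(r\in J_m).\tag{5.1}$$

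First take $m=n$, so that $d(r)\in H$. Let $\int:H\to k$ be the normalized integral and put $\mu=\int\circ\, d|_{J_n}$. Applying $\mathrm{id}\otimes\int$ to (5.1) gives
$$d(r)=\mu(r)1-r_{(-1)}\mu(r_{(0)}).$$
The integral of a semisimple Hopf algebra is ad-invariant, so $\mu\in\operatorname{Hom}_H(M_n,k)$.

Put $\lambda'=\lambda-\mu$. By Theorem 2, $\pi_{\lambda'}-\pi_\lambda$ lowers degree by at least $n$. By (4.1) and the formula for the deformed product,
$$(\pi_{\lambda'}-\pi_\lambda)(r)=\mu(r)1-r_{(-1)}\mu(r_{(0)})=d(r)\qquad(r\in J_n).$$
Every element of $I_{\lambda'}\cap\mathcal T_{\le m}$ differs from an element of $I_\lambda$ by an element of $\mathcal T_{\le m-n}$. Thus $\lambda'$ is $n$-close, and its map $d'$ satisfies
$$d'(r)=d(r)-(\pi_{\lambda'}-\pi_\lambda)(r)=0\qquad(r\in J_n).$$

Suppose that $d'\ne0$, and let $m>n$ be minimal with $d'(J_m)\neq0$. By (5.1), $d'(J_m)$ consists of primitive elements of $B$, so it lies in $V$. The same formula shows that $d'|_{J_m}$ is $H$-colinear. We obtain a nonzero morphism $M_m\to V$, contrary to hypothesis. Hence $d'=0$, which says that $\lambda'$ is $(n+1)$-close.

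The space $I_\lambda\cap\mathcal T_{\le m}$ depends only on $\lambda_{\le m}$. Iterating therefore gives one $\lambda$ that is $n$-close for all $n$. Then $I_\lambda\subset\ker\pi_L$, and the induced map $A^{\sigma_\lambda}\to L$ is an isomorphism because its associated graded map is. ∎

## 6. Minimal relations of tame braidings

**Proposition 6.1.** *If $V$ is tame, then $\operatorname{Hom}(M(V),V)=0$ over $G=G_V$.*

Decompose $V=\bigoplus V_i$ into simple summands, and join two summands if they do not centralize each other. The supports of different connected components commute, and each acts by scalars on the simple summands of the others. So the summands of a component remain simple over the group generated by its own support.

Let $D$ be the sum of the components whose supports generate abelian groups. It is of diagonal type, so $\operatorname{Hom}(M(D),D)=0$ by [AKM, Proposition 6.2].

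**Lemma 6.2.** *Every other component $W$ has the following properties.*

1. $\operatorname{Hom}(M(W),W)=0$.
2. *No simple subobject of $M(W)$ with twist $-1$ centralizes $W$.*
3. *No two simple summands of $W$ have opposite twists.*

*Proof of Proposition 6.1 from the lemma.* Call $D$ and the remaining components *blocks*. The algebra $B$ is the braided tensor product of the Nichols algebras of the blocks. So $M(V)$ is the sum of their relation modules and of the tensor products of pairs of distinct blocks.

A summand that centralizes all of $V$ lies in $D$. Its twist is $-1$, because its square is $1$, and twist $1$ would give a polynomial subalgebra of $B$.

Suppose that $V_l$ embeds in the relation module of a block. By (1) and [AKM], it lies outside that block, and so centralizes it. As a subquotient of a tensor power of that block, it also centralizes all other blocks. Thus it lies in $D$ and has twist $-1$, contradicting (2).

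Suppose instead that $V_l\subset V_i\otimes V_j$, with $i$ and $j$ in different blocks. By symmetry we may assume that $l$ is outside the block of $j$. Then $V_j\subset V_i^*\otimes V_l$ centralizes its own block, hence all of $V$. So $V_j\subset D$ and $\theta_l=-\theta_i$. Now $V_l$ centralizes every block except possibly that of $i$. Since $V_l\not\subset D$, it lies in the block of $i$. This contradicts (3). ∎

### Proof of Lemma 6.2

If $W$ is simple, use $(*)$ and (2.2). Otherwise we work over the group generated by $\operatorname{supp}W$. By the classification [HV1, HV2], $W=\bigoplus W_i$ is one of the following:

- **(a)** a member of the families $\alpha_r$ $(r\ge2)$, $\gamma_r,\delta_r,\varepsilon_r,\phi_4$;
- **(b)** a pair with root system $B_2$ and Nichols algebra of dimension $2304$ or $262144$;
- **(c)** a pair of dimension $10368$ (root system $B_2$) or $6^3\cdot72^3$ (root system $G_2$), or a triple of type $\beta_3'$ or $\beta_3''$.

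Each class is stable under reflections. In (a) and (b) all simple summands have twist $-1$. In (c) the twists are $-1$ or primitive sixth roots of unity. This proves (3). In (a) and (b) we show that all minimal relations have even degree. By (2.2) they then have twist $1$, which gives (1) and (2).

**Case (a).** By [ALS], a twist by a group 2-cocycle makes the braiding diagonal, of simply-laced Cartan type with parameter $-1$. Twisting preserves the degrees of minimal relations. The relations are then the elements $[x_i,x_j]_c$, $[x_{ijk},x_j]_c$ and $x_\alpha^2$ of [An], all of even degree.

**A bound for (b) and (c).** We use the PBW theorem and commutation relations of [HS, §14.1]. There are simple *root modules* $W_\gamma\subset\mathfrak B(W)$, indexed by the positive roots in a convex order. Multiplication identifies the ordered tensor product of the $\mathfrak B(W_\gamma)$ with $\mathfrak B(W)$. The braided commutator of two root modules is a combination of ordered monomials in the roots strictly between them.

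These straightening relations, with the relations of the $\mathfrak B(W_\gamma)$, present $\mathfrak B(W)$. Indeed, straightening terminates, because each step lowers the vector of letter multiplicities lexicographically, or preserves it and removes an inversion. Consequently, compatibly with multidegrees,
$$\text{each simple }X\subset M(W)\text{ embeds in some }M(W_\gamma)\text{ or }W_\gamma\otimes W_{\gamma'},\quad\gamma\ne\gamma'.\tag{6.1}$$

By the lists in [HV1, HV2], either $\mathfrak B(W_\gamma)=k[x]/(x^6)$, or $W_\gamma$ has twist $-1$. In the latter case it is diagonal of dimension two, or of type $\alpha_2$, or one of the examples with Nichols algebra of dimension $12$ or $72$ recalled in §7. All of these have relations of even degree. So in every case $M(W_\gamma)$ has twist $1$, and only the second alternative in (6.1) matters.

**Case (b).** Number the summands so that the positive roots are $(1,0),(0,1),(1,1),(1,2)$. All root modules have twist $-1$. By (6.1), the only possible multidegrees of odd total degree are $(2,1)$, $(1,2)$ and $(2,3)$.

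*Degree three.* Let $\{U,U'\}=\{W_1,W_2\}$, and let $\tau=c^2$ on $U\otimes U'$. Then $\tau$ is the twist of $U\otimes U'$, and the image of $1-\tau$ is isomorphic to $W_{(1,1)}$. Since $\tau$ is semisimple, $\tau^2=1$.

Modulo quadratic relations, the words with two letters from $U$ and one from $U'$ are spanned by
$$U'U^2,\qquad(\operatorname{ad}U)(U')\,U,\qquad(\operatorname{ad}U)^2(U').$$
The decomposition $\mathfrak B(W)=\mathfrak B(W)^{\operatorname{co}\mathfrak B(U)}\#\mathfrak B(U)$ shows that a new relation can occur only in the last space.

Put $c_1=c\otimes\mathrm{id}$ on $U\otimes U\otimes U'$, and let $\tau$ act on the last two factors. The kernel of $U\otimes U\otimes U'\to(\operatorname{ad}U)^2(U')\subset\mathfrak B(W)$ is the kernel of
$$(1+c_1)(1-\tau c_1)(1-\tau)=(1+c_1)(1+\tau c_1\tau)(1-\tau);$$
see [HS, Chapter 13]. The braid relation and $\tau^2=1$ show that the semisimple operators $c_1$ and $\tau c_1\tau$ commute.

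If $x$ is in this kernel, it follows that $(1-\tau)x=y+\tau z$ with $y,z\in\ker(1+c_1)$. Hence
$$2x=(y-z)+(1+\tau)(x+z)\in\ker(1+c_1)+\ker(1-\tau).$$
So $x$ gives a consequence of the quadratic relations.

*Multidegree $(2,3)$.* Take as root modules $Y_m=(\operatorname{ad}W_2)^m(W_1)$ and $W_2$, in the order $Y_0,Y_1,Y_2,W_2$. By [HV1], $\dim Y_2=2$, and $W_2$ and $Y_1$ have one-dimensional homogeneous components. The pair $(Y_2^*,Y_1)$ is obtained from $W$ by reflections, so its support generates the group.

Work in $T(W)/(J_{\le4})$. There, all words of multidegree $(2,3)$ can be straightened except those in $Y_2Y_1$. Dividing by the ordered monomials gives a surjection
$$Y_2\otimes Y_1\to M(W)_{(2,3)}.$$
Let $0\neq y\in Y_1$ have group degree $s$, and let $v\in W_2$ have group degree $g$. Since $y^2=0$,
$$0=(\operatorname{ad}v)(y^2)=(\operatorname{ad}v)(y)\,y+(g\cdot y)\,(\operatorname{ad}v)(y).$$
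The last term is ordered. So the surjection kills $E\otimes y$, where $E=(\operatorname{ad}W_2)(y)$. This is a graded, $s$-stable subspace of $Y_2$. It is nonzero because the group permutes the homogeneous lines of $Y_1$ transitively.

If $\operatorname{supp}Y_2$ has two elements, then $s$ interchanges them, so $E=Y_2$.

Otherwise $Y_2$ has central support, and $s$ acts on it with two distinct eigenvalues. The twist then has two distinct eigenvalues on $Y_2\otimes y$. Choose $v$ with $(\operatorname{ad}v)(y)\ne0$. Since $gs$ is central, $s\cdot v=av$ and $g\cdot y=a'y$ for scalars $a,a'$, and $aa'=\theta_{Y_2}=-1$. So $(\operatorname{ad}v)(y)\otimes y$ has twist $-(aa')^2=-1$, and it spans the $(-1)$-eigenspace in $Y_2\otimes y$.

In both cases the surjection kills everything of twist $-1$. By (2.2), $M(W)_{(2,3)}=0$.

**Case (c).** Suppose that $X\subset W_\gamma\otimes W_{\gamma'}$ violates (1) or (2). Put $d=\gamma+\gamma'-\alpha_l$ if $X\cong W_l$, and $d=\gamma+\gamma'$ if $X$ centralizes $W$. Then $d\neq0$, and $d$ is a sum of two or three roots that are not all equal.

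Double braiding with a one-dimensional object $U$ defines a character $\mu_U$ of the root lattice. We have $\mu_U(d)=1$ whenever $U$ centralizes every object that centralizes $W$. This holds for all $U$ used below.

These conditions on $d$ are invariant under reflections. We may therefore assume that $W_1$ is one-dimensional, and that in rank three the type is $\beta_3'$. The twist $\zeta$ of $W_1$ has order $6$. We list each character by its values on the simple roots, using the data of [HV1, HV2].

*Root system $G_2$.* Here $\mu_{W_1}=(\zeta^2,\zeta^{-1})$, so $d_2\equiv2d_1\pmod6$. The same condition for the reflected pair $(W_{(1,3)},W_2^*)$ gives $d_2\equiv d_1\pmod6$. Hence $d\in6\mathbb Z^2$.

The positive roots are $(1,0),(0,1),(1,1),(1,2),(1,3),(2,3)$. Each of the forms $d_1$ and $d_2-d_1$ has absolute value at most $2$ on roots, and equals $2$ on only one root. So both have absolute value at most $5$ on $d$, which forces $d=0$.

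*Root system $B_2$.* Again $\mu_{W_1}=(\zeta^2,\zeta^{-1})$. The three-dimensional summand has a basis $(x_s)$ on which its support acts by minus the permutation action. The line $U=k\sum_sx_s\otimes x_s$ is a subobject, with $\mu_U=(\zeta^{-2},1)$. Hence $3\mid d_1$ and $6\mid d_2$.

The list of roots in (b) gives $|d_2|\le5$, so $d_2=0$. Then $d_1=\pm3$, which forces all three roots to equal $\pm\alpha_1$. This is impossible.

*Type $\beta'_3$.* Use $W_1$, $W_2$, the line $U\subset W_3^{\otimes2}$ defined as above, and the sign character of the action on $\operatorname{supp}W_3$, placed in trivial degree. The last is allowed because objects centralizing $W$ have central support. The four characters are
$$(\zeta^2,\zeta^{-1},1),\quad(\zeta^{-1},\zeta^2,\zeta^{-1}),\quad(1,\zeta^{-2},1),\quad(1,1,-1).$$
They force $d\in6\mathbb Z^3$. The positive roots have coordinates
$$100,\ 010,\ 001,\ 110,\ 011,\ 111,\ 012,\ 112,\ 122,\ 123,\ 124,\ 134,\ 234.$$
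Each of $d_1$, $d_2-d_1$ and $d_3-d_2$ has absolute value at most $2$ on roots, and equals $2$ on only one root. As for $G_2$, this forces $d=0$.

Each case gives a contradiction, and Lemma 6.2 is proved. ∎

## 7. Proof of Theorem 1

**Solvable groups give tame braidings.** Let $W$ be simple with $\dim\mathfrak B(W)<\infty$, and suppose that its support generates a non-abelian finite solvable group. By [AHV, Theorem 6.14], $W$ is one of the following examples. For their presentations see [AGr, GV, HLV].

| Support | $\dim\mathfrak B(W)$ | $\theta_W$ | Degrees of relations |
|---|---|---|---|
| transpositions in $\mathbb S_3$ | 12 | $-1$ | 2 |
| transpositions or 4-cycles in $\mathbb S_4$ | 576 | $-1$ | 2 |
| affine racks over $\mathbb F_5$ | 1280 | $-1$ | 2, 4 |
| affine racks over $\mathbb F_7$ | 326592 | $-1$ | 2, 6 |
| tetrahedron rack | 72 | $-1$ | 2, 6 |
| tetrahedron rack | 5184 | of order 3 | 2, 3, 6 |

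All of them satisfy $(*)$, and the same list applies to $W^*$. This proves the last sentence of Theorem 1. The two known examples over $\mathbb S_5$ are self-dual and quadratic with twist $-1$, so they are tame too.

**Lemma 7.1.** *Let $R$ be a finite-dimensional connected graded Hopf algebra in ${}^{G}_{G}\mathcal{YD}$, generated by $R_1$. If $R_1$ is tame and $G=G_{R_1}$, then $R=\mathfrak B(R_1)$.*

*Proof.* Among counterexamples of a given dimension, choose one with $\dim R_1$ maximal. Its space of primitives is $W=R_1\oplus W'$, with $0\ne W'\subset(R^+)^2$. Let $R'$ be the graded Hopf algebra associated with the coradical filtration of $R$. It contains $\mathfrak B(W)$, which is therefore finite-dimensional.

An isolated summand of $W$ inside $W'$ centralizes $R_1$, so its support is central. An isolated summand inside $R_1$ is isolated there. Thus $W$ and $W^*$ are tame.

The dual of $R'$ is generated by $W^*$. By maximality it is a Nichols algebra, so $R'=\mathfrak B(W)$.

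Consider the Hopf surjection $T(W)\to R$. If it did not kill the defining ideal of $\mathfrak B(W)$, the surviving relations of least degree would map to primitive elements. This would give a nonzero morphism $M(W)\to W$, contrary to Proposition 6.1. So we obtain a surjection $\mathfrak B(W)\to R$, which is bijective by dimension. Then $W\cap(R^+)^2=0$, a contradiction. ∎

**Change of realization.** Let $L$ be as in Theorem 1 and put $G=G_V$. An $H$-Yetter–Drinfeld submodule $E\subset V^{\otimes n}$ satisfies
$$c(V\otimes E)=E\otimes V,\qquad c(E\otimes T(V))=T(V)\otimes E.$$
The first equality makes $E$ stable under $G$. For $e=\sum_g e_g\in E$ we have $c(e\otimes x)=\sum_g g\cdot x\otimes e_g$. The elements of $G\subset GL(V)$ are linearly independent as operators on $T(V)$, so the second equality makes $E$ graded by $G$.

The same two formulas show that an $H$-Yetter–Drinfeld morphism $J_n\to V$, which commutes with these braidings, is $G$-linear and $G$-graded. Hence Proposition 6.1 gives $\operatorname{Hom}_{\mathcal{YD}}(M,V)=0$ over $H$.

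Write $\operatorname{gr}L=R\#H$. The coradically graded Hopf algebra $R$ embeds in the quantum shuffle algebra of $V$. By the argument just given, it is a Hopf algebra in ${}^G_G\mathcal{YD}$. Its dual is generated by the tame module $V^*$, so Lemma 7.1 gives $R=\mathfrak B(V)$.

Thus $L$ is a lifting. Since $V$ has finite monodromy, Theorem 3 gives $L\cong A^{\sigma_\lambda}$ for some $\lambda\in\operatorname{Hom}_H(M,k)$. This proves Theorem 1, and the case of a solvable group algebra $H$ is the Corollary. ∎

## References

- [AG] I. Angiono, A. García Iglesias, *Liftings of Nichols algebras of diagonal type II. All liftings are cocycle deformations*, Selecta Math. 25 (2019); arXiv:1605.03113.
- [AGr] N. Andruskiewitsch, M. Graña, *From racks to pointed Hopf algebras*, Adv. Math. 178 (2003).
- [AGu] I. Angiono, O. S. Gutiérrez, *Pointed Hopf algebras over non-abelian groups with decomposable braidings, II*, arXiv:2612.06253.
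- [AHV] N. Andruskiewitsch, I. Heckenberger, L. Vendramin, *Pointed Hopf algebras of odd dimension and Nichols algebras over solvable groups*, arXiv:2411.02304.
- [AKM] I. Angiono, M. Kochetov, M. Mastnak, *On rigidity of Nichols algebras*, arXiv:1412.2147.
- [ALS] I. Angiono, S. Lentner, G. Sanmarco, *Pointed Hopf algebras over non-abelian groups with non-simple standard braidings*, arXiv:2206.10726.
- [An] I. Angiono, *On Nichols algebras of diagonal type*, J. Reine Angew. Math. 683 (2013).
- [AnS] I. Angiono, G. Sanmarco, *Pointed Hopf algebras over non abelian groups with decomposable braidings, I*, J. Algebra 549 (2020).
- [AS] N. Andruskiewitsch, H.-J. Schneider, *On the classification of finite-dimensional pointed Hopf algebras*, Ann. of Math. 171 (2010).
- [GJ] E. Getzler, J. D. S. Jones, *The cyclic homology of crossed product algebras*, J. Reine Angew. Math. 445 (1993).
- [GM] A. García Iglesias, M. Mombelli, *Representations of the category of modules over pointed Hopf algebras over $\mathbb S_3$ and $\mathbb S_4$*, Pacific J. Math. 252 (2011).
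- [GV] A. García Iglesias, C. Vay, *Finite-dimensional pointed or copointed Hopf algebras over affine racks*, J. Algebra 397 (2014).
- [HLV] I. Heckenberger, A. Lochmann, L. Vendramin, *Braided racks, Hurwitz actions and Nichols algebras with many cubic relations*, Transform. Groups 17 (2012).
- [HS] I. Heckenberger, H.-J. Schneider, *Hopf algebras and root systems*, AMS, 2020.
- [HV1] I. Heckenberger, L. Vendramin, *The classification of Nichols algebras over groups with finite root system of rank two*, arXiv:1311.2881.
- [HV2] I. Heckenberger, L. Vendramin, *A classification of Nichols algebras of semi-simple Yetter–Drinfeld modules over non-abelian groups*, arXiv:1412.0857.
- [KKP] L. Katzarkov, M. Kontsevich, T. Pantev, *Hodge theoretic aspects of mirror symmetry*, Proc. Sympos. Pure Math. 78 (2008).
- [KS1] M. Kapranov, V. Schechtman, *Shuffle algebras and perverse sheaves*, arXiv:1904.09325.
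- [KS2] M. Kapranov, V. Schechtman, *PROBs and perverse sheaves I. Symmetric products*, arXiv:2102.13321.
- [KS3] M. Kapranov, V. Schechtman, *Parabolic induction and perverse sheaves on $\mathfrak h/W$*, arXiv:2006.04285.
- [Lo] J.-L. Loday, *Cyclic homology*, Springer, 1992.
- [Ma] Z. Y. Ma, *Weight filtration of Hurwitz spaces and quantum shuffle algebras*, arXiv:2601.03871.
- [Mas] A. Masuoka, *Abelian and non-abelian second cohomologies of quantized enveloping algebras*, J. Algebra 320 (2008).
- [Me] E. Meir, *Geometric perspective on Nichols algebras*, J. Algebra 601 (2022).
- [Q] D. Quillen, *Algebra cochains and cyclic cohomology*, Publ. Math. IHÉS 68 (1988).
- [Sa] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).
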